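\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Optimal Arithmetic Circuits for Logarithms and Abelian Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article determines the \emph{rational complexity} of the logarithm, the number of arithmetic operations needed to approximate it to $n$ bits on a compact interval. It is $\Theta(\log n)$, and additions and multiplications suffice. This closes the gap between the lower bound $\Omega(\log n)$ and the upper bound $O(\log^2 n)$ given by the arithmetic--geometric mean. The same bound holds for every real power and for every integral of an algebraic function, including $\arctan x$ and the incomplete elliptic integrals, and it is optimal unless the function is rational. For the exponential function, the upper bound improves to $O(\log^2 n/\log\log n)$.
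\end{abstract}

\section{Introduction}

Newton's method doubles the number of correct digits at each step, so $O(\log n)$ arithmetic operations evaluate an algebraic function to $n$ bits. Brent and Salamin \cite{Brent,Salamin} showed that the arithmetic--geometric mean (AGM) brings the same rate of convergence to transcendental quantities. It evaluates $\log x$ in $O(\log n)$ steps. Each step contains a square root, however, and evaluating these roots raises the cost to $O(\log^2 n)$ arithmetic operations.

Borwein and Borwein \cite{BB87,BB88} proposed classifying the familiar functions by such operation counts. They call the least number of operations $+,-,\times,\div$ in an $n$-bit rational approximation the \emph{rational complexity} of a function. For the logarithm, it is known to lie between $\Omega(\log n)$ and $O(\log^2 n)$. The first question raised by this classification has thus been open: is the logarithm harder than the square root?

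This article shows that it is not. More generally, the integral of \emph{any} algebraic function has rational complexity $O(\log n)$.

The construction rests on a quadratic identity for theta functions which doubles both the period matrix $\tau$ and the argument $z$. The AGM places its input in $\tau$, and following $\tau$ through the identity requires square roots. Here the input is placed in $z$. The quantities that depend only on $\tau$ then become constants of the circuit, and each step is a \emph{bilinear map}.

To illustrate, start from the pairs $(u_0,u_1)=(1,x)$ and $(v_0,v_1)=(1,c_0x)$ and repeat
\begin{equation}\label{eq:intro}
\begin{aligned}
(u_0,u_1)&\mapsto\bigl(c_1(u_0^2+u_1^2),\ c_2u_0u_1\bigr),\\
(v_0,v_1)&\mapsto\bigl(c_3(v_0u_0+v_1u_1),\ c_4(v_1u_0+v_0u_1)\bigr),
\end{aligned}
\end{equation}
with constants that change from step to step. For every real $\alpha$ with $|\alpha|\le\frac14$, the constants can be chosen so that after $2\log_2n+O(1)$ steps a constant multiple of $v_0/u_0$ equals $x^\alpha$ to $n$ bits. The number of steps does not depend on $\alpha$. Taking $\alpha\approx2^{-n}$ in $(x^\alpha-1)/\alpha$ therefore yields the logarithm.

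The delicate point is the error analysis. The starting values agree with theta functions only up to a relative error $e^{-\Theta(n)}$, while the iteration has degree $\Theta(n^2)$ and constants of size $e^{\Theta(n)}$. Positivity of the constants keeps the error under control.

Write $C_f(n)$ for the rational complexity of $f$ on a compact interval $I$, and $C_f^\times(n)$ for the same quantity without divisions. The results are as follows.
\begin{enumerate}
\item If $f$ is analytic on $I$, is not a rational function, and either has an algebraic derivative or is a real power $x^\alpha$, then
\[\log_2n-O(1)\le C_f(n)\le C_f^\times(n)=O(\log n)\]
(Theorem~\ref{thm:main}). This covers $\log$, $\arctan$, $\arcsin$ and Abelian integrals of all three kinds on curves of every genus.
\item The functions with $C_f^\times(n)=O(\log n)$ are closed under logarithms and real powers (Corollary~\ref{cor:closure}).
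\item The functions $\exp$, $\sin$, $\cos$, and all elementary functions built without singularities on $I$, satisfy $C_f^\times(n)=O(\log^2n/\log\log n)$ (Theorem~\ref{thm:exp}). This bound is not shown to be optimal.
\end{enumerate}

Throughout, the constants in an approximation may depend on $n$ and are not charged for. For the logarithm, they can be taken to be rationals computable in time polynomial in $n$ (Remark~\ref{rem:constants}). No improvement in bit complexity is claimed.

\section{Related Works}

We know of no earlier $o(\log^2n)$ bound on the rational complexity of the logarithm, of an irrational power, or of the exponential function.

\medskip\noindent
\textbf{\emph{Operation Counts for Elementary Functions}}: Evaluating a Taylor or Chebyshev approximation directly takes $O(n)$ operations, or $O(\sqrt n)$ nonscalar multiplications \cite{PS}. Newman \cite{Newman} and Borwein and Borwein \cite{BB87,BB88} observed that the AGM gives approximations of higher degree which are far cheaper to evaluate. This costs $O(\log^2n)$ operations for the logarithm, and Newton inversion then gives $O(\log^3n)$ for the exponential. If a square root counts as one operation, the AGM already achieves $O(\log n)$ for the logarithm. The present bounds use neither square roots nor divisions.

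\medskip\noindent
\textbf{\emph{Composite Rational Approximations}}: Zolotarev's best approximations to the sign function are compositions of maps of low degree \cite{NF}, and composite approximations also exist for $p$-th roots \cite{GN}. The first line of \eqref{eq:intro} is the degree-two Zolotarev iteration in homogeneous form. These works approximate algebraic functions. The second line of \eqref{eq:intro} is what produces transcendental ones.

\medskip\noindent
\textbf{\emph{Theta Function Algorithms}}: The doubling identity of Section~\ref{sec:doubling} is classical. Identities of this kind underlie quadratically convergent algorithms for periods \cite{BM} and theta values \cite{Labrande,LT}. The latter also recover an unknown scale factor from the homogeneity of an iteration, and they take square roots at every step. Tracking the scale of a translated theta vector is also the mechanism of the pairing algorithms of Lubicz and Robert \cite{LR}. The lower bound below is a quantitative form of Gonchar's principle that very fast rational approximation forces single-valuedness \cite{Gonchar}.

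\section{Preliminaries}

This section fixes the model and recalls the classical facts used later.

\subsection{Circuits and rational complexity}

A \emph{circuit} is a straight-line program with gates $+,-,\times,\div$ whose operands are inputs, complex constants or earlier gates. Its \emph{size} is the number of gates.

\begin{definition}[Rational complexity]
Let $f:K\to\C$ with $K\subset\C$ compact. Then $C_f(n)$ is the least size of a circuit which never divides by zero on $K$ and whose output is within $2^{-n}$ of $f$ on $K$. The least size of such a circuit without divisions is $C_f^\times(n)$.
\end{definition}

For a real function on a real interval, complex constants are only a convenience. Separating real and imaginary parts increases the size by a constant factor.

Fix a compact interval $I$ of positive length. A function $f:I\to\C$ is \emph{analytic} if it extends holomorphically to a neighborhood of $I$. By Bernstein's theorem \cite[Chapter~8]{Trefethen}, it is then within $\eps$ of a polynomial of degree $O(\log(1/\eps))$. Let $\Lc$ be the class of analytic $f$ with $C_f^\times(n)=O(\log n)$. Let $\Ec\supseteq\Lc$ be the class with $C_f^\times(n)=O(\log^2n/\log\log n)$. Both are $\C$-algebras containing $x$.

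The next two lemmas are standard in substance. Their proofs are in Appendix~\ref{app:proofs}.

\begin{lemma}[Sensitivity]\label{lem:sens}
Let $B\ge2$, and consider a division-free circuit of size $s\ge1$ whose inputs and constants have modulus at most $B-1$. Changing each of them by at most $\eta\le\frac12$ changes the output by at most $4sB^{2^s}\eta$.
\end{lemma}

\begin{lemma}[Algebraic operations]\label{lem:alg}
Let $\mathcal C$ be $\Lc$ or $\Ec$, and let $y$ be analytic on $I$.
\begin{enumerate}
\item If $P\in\mathcal C[Y]$, $P(y)=0$, and $P'(y)$ has no zero on $I$, then $y\in\mathcal C$.
\item If $y$ is algebraic over $\C(x)$, then $y\in\Lc$.
\end{enumerate}
\end{lemma}

Division by a number $U$ with $|U-1|\le\frac12$ will be carried out through
\begin{equation}\label{eq:recip}
\prod_{j<J}\bigl(1+(1-U)^{2^j}\bigr)=\frac{1-(1-U)^{2^J}}{U},
\end{equation}
which takes $O(J)$ gates and has relative error at most $2^{-2^J}$.

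\subsection{Theta functions and Riemann surfaces}\label{sec:theta}

The following facts can be found in \cite{Mumford,FK}. For a symmetric complex $g\times g$ matrix $\tau$ with positive definite imaginary part, and for $w\in\C^g$, put
\[\theta(w;\tau)=\sum_{k\in\Z^g}\exp\bigl(\pi i\,k\cdot\tau k+2\pi i\,k\cdot w\bigr).\]
This function is entire and even in $w$. For $j,k\in\Z^g$,
\begin{equation}\label{eq:quasi}
\theta(w+j+\tau k;\tau)=\exp\bigl(-\pi i\,k\cdot\tau k-2\pi i\,k\cdot w\bigr)\,\theta(w;\tau).
\end{equation}
For $g=1$ and $T>0$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\theta(w;i/T)=\sqrt T\sum_{k\in\Z}e^{-\pi T(w+k)^2}.
\end{equation}
In particular, $\theta(w;i/T)>0$ for real $w$, and for all complex $w$,
\begin{equation}\label{eq:major}
|\theta(w;i/T)|\le e^{\pi T(\Im w)^2}\,\theta(\Re w;i/T).
\end{equation}

A compact Riemann surface $X$ of genus $g$ has a homology basis $A_1,\dots,A_g,B_1,\dots,B_g$ and a basis of holomorphic differentials whose $A$-periods form the identity matrix. Their $B$-periods form a symmetric matrix $\tau_0$ with positive definite imaginary part. Integrating them gives a holomorphic map $z:\widetilde X\to\C^g$ on the universal cover. A deck transformation has \emph{class} $(j,k)$ if its homology class is $\sum j_lA_l+\sum k_lB_l$. It then changes $z$ by $j+\tau_0k$.

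Any two distinct points of $X$ are the poles of a meromorphic differential with simple poles and residues $1$ and $-1$. Every meromorphic function on a compact Riemann surface is algebraic over the field generated by any nonconstant one.

\section{Theta doubling}\label{sec:doubling}

This section introduces the iteration behind the upper bounds and applies it to powers and logarithms. Let $G=\{0,1\}^g$ with addition modulo $2$. Since $\theta$ is $\Z^g$-periodic, $\theta(w+\nu/2;\tau)$ depends only on $\nu$ modulo $2$. Write
\[\Theta(w)=\bigl(\theta(w+\nu/2;\tau)\bigr)_{\nu\in G}.\]

\begin{definition}[Doubling iteration]\label{def:iter}
Fix $\tau$ and $a\in\C^g$ such that $\theta(c+\nu/2;2^j\tau)\ne0$ for all $c\in\{0,a\}$, $\nu\in G$ and $j\ge1$. For $c\in\{0,a\}$ and $v,u\in\C^G$, define
\[B_j^c(v,u)_\nu=\frac{2^{-g}}{\theta(c+\nu/2;2^{j+1}\tau)}\sum_{\delta\in G}v_{\delta+\nu}\,u_\delta .\]
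Starting from $u^{(0)}=u$ and $v^{(0)}=v$, set
\[u^{(j+1)}=B_j^0(u^{(j)},u^{(j)}),\qquad v^{(j+1)}=B_j^a(v^{(j)},u^{(j)}).\]
The outputs after $m$ steps are $U_m(u)=u^{(m)}_0$ and $V_m^a(v,u)=v^{(m)}_0$.
\end{definition}

Both outputs are computed by a division-free circuit of size $O(4^gm)$. For $g=1$ this is the iteration \eqref{eq:intro}.

\begin{lemma}[Doubling]\label{lem:doubling}
Let $N=2^m$. The polynomial $U_m$ is homogeneous of degree $N$. The polynomial $V_m^a$ is linear in $v$ and homogeneous of degree $N-1$ in $u$. For all $z\in\C^g$,
\[U_m(\Theta(z))=\theta(Nz;N\tau),\qquad V_m^a(\Theta(z+a),\Theta(z))=\theta(Nz+a;N\tau).\]
\end{lemma}

\begin{proof}
The degrees follow by induction. For the values, we use the identity
\begin{equation}\label{eq:landen}
2^{-g}\sum_{\delta\in G}\theta(w+c+\delta/2;\tau)\,\theta(w+\delta/2;\tau)=\theta(c;2\tau)\,\theta(2w+c;2\tau).
\end{equation}
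To verify it, expand the two series on the left with indices $k$ and $l$. The average over $\delta$ keeps exactly the terms with $k\equiv l\pmod 2$. Substituting $k=r+s$ and $l=r-s$ turns such a term into
\[\exp\bigl(2\pi i\,s\cdot\tau s+2\pi i\,s\cdot c\bigr)\exp\bigl(2\pi i\,r\cdot\tau r+2\pi i\,r\cdot(2w+c)\bigr).\]
Summing over $r,s\in\Z^g$ gives the right side.

Apply \eqref{eq:landen} with $2^j\tau$ in place of $\tau$, with $w=2^jz$, and with $c=\nu/2$ or $c=a+\nu/2$. Induction on $j$ gives
\[u^{(j)}_\nu=\theta(2^jz+\nu/2;2^j\tau),\qquad v^{(j)}_\nu=\theta(2^jz+a+\nu/2;2^j\tau).\qedhere\]
\end{proof}

Intuitively, the iteration measures scale. Suppose that $u=\lambda\Theta(z)$ and $v=\mu\Theta(z+a)$ for unknown factors $\lambda$ and $\mu$. If $\Im z$ is small, both theta values in Lemma~\ref{lem:doubling} tend to $1$ exponentially fast in $N$. Hence $V_m^a/U_m$ converges quadratically to $\mu/\lambda$.

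For $\tau$ near $0$, each entry of $\Theta$ is nearly a single Gaussian. The \emph{directions} of $\Theta(z)$ and $\Theta(z+a)$ are then linear in a suitable variable $x$, while their relative \emph{scale} is a power of $x$. The following theorem exploits this. Let $D=\{x\in\C:|x-1|\le\frac12\}$, with principal branches understood.

\begin{theorem}[Powers]\label{thm:power}
For every real $\alpha$ with $|\alpha|\le\frac14$ and every $n\ge2$, there is a division-free circuit of size $O(\log n)$ approximating $x^\alpha$ within $2^{-n}$ on $D$. The implied constant does not depend on $\alpha$.
\end{theorem}

\begin{proof}
All implied constants in this proof are absolute. Let $S$ be a sufficiently large power of two, and put
\[T=4S,\qquad N=2^m=TS,\qquad \tau=i/T,\qquad a=\alpha/2.\]
For $x\in D$, let $\ell=\log x$ and $z=\frac14+\frac{\ell}{\pi T}$. Note that $|\ell|<1$ and $|\Im\ell|\le\pi/6$. By \eqref{eq:poisson}, the constants of Definition~\ref{def:iter} are positive. Thus $U_m$ and $V_m^a$ are defined and have nonnegative coefficients.

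\emph{The end of the iteration.} We have $N\tau=iS$ and $|\Im Nz|\le S/6$. For $c\in\{0,a\}$, the defining series gives
\begin{equation}\label{eq:end}
|\theta(Nz+c;iS)-1|\le2\sum_{k\ge1}e^{-\pi S(k^2-k/3)}=O(e^{-2S}).
\end{equation}

\emph{The start of the iteration.} Put $\gamma(w)=\sqrt T\,e^{-\pi Tw^2}$ and $\Gamma(w)=\bigl(\gamma(w),\gamma(w-\frac12)\bigr)$. Let $c\in\{0,a\}$, and let $w$ be $z+c$ or $z+c-\frac12$. Then $w=t+\frac{\ell}{\pi T}$ with $t$ real and $|t|\le\frac38$. For integers $k\ne0$ we have $k^2+2kt\ge|k|/4$, so \eqref{eq:poisson} gives
\[\left|\frac{\theta(w;\tau)}{\gamma(w)}-1\right|\le\sum_{k\ne0}e^{-\pi T|k|/4+2|k|}=O(e^{-\pi S}).\]
Hence the entries of $\Gamma(z)$ and $\Gamma(z+a)$ equal those of $\Theta(z)$ and $\Theta(z+a)$ up to a relative error $\eta=O(e^{-\pi S})$.

\emph{Propagation of the error.} Let $F$ be $U_m$ or $V_m^a$, and let $c$ be $0$ or $a$ accordingly. Regard $F$ as a form of degree $N$ in the four starting entries. Replacing the theta values by the Gaussians changes each monomial by a relative error of at most $(1+\eta)^N-1=O(N\eta)$.

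Since $F$ has nonnegative coefficients, the sum of the moduli of its terms is $F$ evaluated at the moduli of the theta values. By \eqref{eq:major} and $\pi T(\Im z)^2\le1/T$, each modulus is at most $e^{1/T}$ times the corresponding theta value with $\Re z$ in place of $z$. Lemma~\ref{lem:doubling}, applied at $\Re z$, bounds this sum by
\[e^{N/T}\,\theta(N\Re z+c;iS)\le2e^S.\]
The value of $F$ therefore changes by $O(S^2e^{-(\pi-1)S})=O(e^{-2S})$. With Lemma~\ref{lem:doubling} and \eqref{eq:end}, this proves
\begin{equation}\label{eq:gauss}
U_m(\Gamma(z))=1+O(e^{-2S}),\qquad V_m^a(\Gamma(z+a),\Gamma(z))=1+O(e^{-2S}).
\end{equation}

\emph{The circuit.} Put $\kappa=e^{-\pi T(a/2+a^2)}$. Expanding the squares in $\gamma$ gives
\[\Gamma(z+c)=\gamma(z+c)\,\bigl(1,e^{\pi Tc}x\bigr),\qquad \kappa\,\gamma(z)=x^\alpha\,\gamma(z+a).\]
Moreover, $\gamma(z)$ is a constant multiple of $\exp\bigl(-\frac\ell2-\frac{\ell^2}{\pi T}\bigr)$. The latter function of $x$ is holomorphic on $|x-1|\le\frac34$, where its modulus lies between two positive absolute constants. So a Taylor polynomial $p(x)$ of degree $O(\log N)$ satisfies
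\[p(x)=\lambda\,\gamma(z),\qquad |\lambda-1|\le\frac1{10N}\qquad\text{on }D,\]
where $\lambda$ depends on $x$. The circuit evaluates $p$ by Horner's rule and starts the iteration from
\[u=p(x)\,(1,x)=\lambda\,\Gamma(z),\qquad v=\kappa\,p(x)\,\bigl(1,e^{\pi Ta}x\bigr)=\lambda x^\alpha\,\Gamma(z+a).\]
By homogeneity and \eqref{eq:gauss}, the outputs are
\[U=\lambda^N\bigl(1+O(e^{-2S})\bigr),\qquad V=\lambda^Nx^\alpha\bigl(1+O(e^{-2S})\bigr).\]
Since $|\lambda^N-1|\le e^{1/10}-1$, we have $|U-1|\le\frac12$. Multiplying $V$ by the product \eqref{eq:recip} with $2^J=4S$ gives $x^\alpha+O(e^{-2S})$. The whole circuit has size $O(\log S)$, and a suitable $S=O(n)$ makes the error at most $2^{-n}$.
\end{proof}

\begin{corollary}[Logarithm]\label{cor:log}
On $D$, the logarithm satisfies $C^\times_{\log}(n)=O(\log n)$.
\end{corollary}

\begin{proof}
Let $\alpha=2^{-n-1}$. Since $|\log x|<1$ on $D$, the quotient $(x^\alpha-1)/\alpha$ is within $\alpha$ of $\log x$. Approximating $x^\alpha$ within $2^{-2n-2}$ by Theorem~\ref{thm:power} adds an error of at most $2^{-n-1}$.
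\end{proof}

\begin{remark}[The constants]\label{rem:constants}
The constants in this circuit are explicit exponentials, reciprocals of theta values and Taylor coefficients. They have modulus $e^{O(n)}$ and can be evaluated to $n^{O(1)}$ bits in time $n^{O(1)}$ from their series. The circuit has size $O(\log n)$, so Lemma~\ref{lem:sens} shows that this precision suffices. Hence a circuit with rational constants can be written down in time polynomial in $n$.
\end{remark}

The restriction to $D$ is removed by extracting a root of fixed order.

\begin{corollary}[Closure under logarithms and powers]\label{cor:closure}
Let $\mathcal C$ be $\Lc$ or $\Ec$. If $h$ is analytic on $I$ and $e^h\in\mathcal C$, then $h\in\mathcal C$, and $e^{\alpha h}\in\mathcal C$ for every real $\alpha$.
\end{corollary}

\begin{proof}
Choose an integer $M\ge1$ such that $y=e^{h/M}$ satisfies $|y-1|\le\frac14$ on $I$ and $\log y=h/M$. It is a simple root of $Y^M-e^h$, so $y\in\mathcal C$ by Lemma~\ref{lem:alg}. Approximations to $y$ within $\frac14$ lie in $D$, where logarithms and powers are Lipschitz. Feeding them into Corollary~\ref{cor:log} gives $h=M\log y\in\mathcal C$. For the power, choose an integer $L\ge\max(1,4|\alpha|)$ and apply Theorem~\ref{thm:power} in the same way to $e^{\alpha h}=(y^{\alpha/L})^{LM}$.
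\end{proof}

\begin{example}[Inverse trigonometric functions]
The function $\arctan x$ is a constant multiple of $\log\frac{1+ix}{1-ix}$, so it lies in $\Lc$ on every compact interval. Likewise, $\arcsin x=-i\log\bigl(ix+\sqrt{1-x^2}\bigr)$ lies in $\Lc$ on compact subintervals of $(-1,1)$.
\end{example}

\section{Abelian integrals and optimality}

Integrals such as $\int dx/\sqrt{1-x^5}$ are not elementary, so Corollary~\ref{cor:closure} does not reach them. This section treats them by running the doubling iteration on a multiple of the period matrix of the underlying curve. It then proves the matching lower bound and turns to the exponential function.

\begin{theorem}[Abelian integrals]\label{thm:abel}
If $f$ is analytic on $I$ and $f'$ is algebraic over $\C(x)$, then $f\in\Lc$.
\end{theorem}

Let $X$ be the compact Riemann surface of the field $\C(x,f')$, with the notation of Section~\ref{sec:theta}. The given branch of $f'$ defines a holomorphic section of $x$ over a neighborhood of $I$. Lift this section to $\widetilde X$. Functions on $\widetilde X$ can then be restricted to $I$.

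\begin{definition}[Multiplicative and additive functions]
A meromorphic function on $\widetilde X$ is \emph{multiplicative} if there is $b\in\C^g$ such that every deck transformation of class $(j,k)$ multiplies it by $e^{-2\pi i\,k\cdot b}$. It is \emph{additive} if there is $b\in\C^g$ such that every such transformation adds $-2\pi i\,k\cdot b$ to it.
\end{definition}

\begin{lemma}[Functions with periods]\label{lem:periods}
Every multiplicative or additive function $\varphi$ without poles on $I$ belongs to $\Lc$.
\end{lemma}

\begin{proof}
If $g=0$, then $\varphi$ is algebraic and Lemma~\ref{lem:alg} applies. So assume $g\ge1$.

\emph{Choice of parameters.} Let $\rho>0$ be the least eigenvalue of $\Im\tau_0$, and let $|\cdot|$ be the Euclidean norm. Choose positive integers $L$ and $M$ so large that
\[\frac{|b|}{L}\le\frac\rho8,\qquad |\Im z|\le\frac{M\rho}8\ \text{ on }I,\qquad \sum_{k\in\Z^g\setminus\{0\}}e^{-\pi M\rho|k|^2/2}\le\frac12.\]
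Put $\tau=M\tau_0$ and $a=Mb/L$, and abbreviate $\theta(w;\tau)$ to $\theta(w)$. For every $j\ge0$ and every $w$ with $|\Im w|\le2^jM\rho/4$,
\begin{equation}\label{eq:near1}
|\theta(w;2^j\tau)-1|\le\sum_{k\ne0}e^{-2^j\pi M\rho(|k|^2-|k|/2)}\le\Bigl(\sum_{k\ne0}e^{-\pi M\rho|k|^2/2}\Bigr)^{2^j}\le2^{-2^j}.
\end{equation}
On $I$, this applies to $w=2^jz+ta+\nu/2$ and to $w=ta+\nu/2$ for all complex $t$ with $|t|\le1$. In particular, the iterations $U_m$ and $V_m^{ta}$ are defined, and their constants are bounded independently of $m$.

\emph{Algebraic starting values.} Let $H$ be the group of deck transformations whose class $(j,k)$ has $k\in2M\Z^g$. It has finite index, so $\widetilde X/H$ is compact. Every $H$-invariant meromorphic function is therefore algebraic over $\C(x)$. If it has no pole on $I$, it lies in $\Lc$ by Lemma~\ref{lem:alg}.

Write $\partial_a$ for the derivative of $\theta$ in its first argument along $a$, and consider
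\[r_t=\frac{\Theta(z+ta)}{\theta(z+ta)},\qquad \dot r=\frac{\partial r_t}{\partial t}\Big|_{t=0},\qquad q=\frac{\theta(z)}{\theta(z+a)},\qquad \zeta=\frac{\partial_a\theta(z)}{\theta(z)}.\]
By \eqref{eq:near1}, these have no poles on $I$, and $q$ has no zeros there. An element of $H$ changes $z$ by $j+\tau k'$, where $k'=k/M\in2\Z^g$. By \eqref{eq:quasi}, it multiplies the $\nu$-th entry of $r_t$ by $e^{-\pi i\,k'\cdot\nu}=1$. So the entries of $r_0$, $r_1$ and $\dot r$ lie in $\Lc$.

The same element multiplies $q$ by $e^{2\pi i\,k'\cdot a}$ and adds $-2\pi i\,k'\cdot a$ to $\zeta$. Note that $L\,k'\cdot a=k\cdot b$. Hence $\varphi q^L$ is $H$-invariant in the multiplicative case, and $\varphi-L\zeta$ is $H$-invariant in the additive case. Since Lemma~\ref{lem:alg} provides reciprocals, it remains to prove $q,\zeta\in\Lc$.

\emph{Computing $q$.} Let $N=2^m\ge2$. By Bernstein's theorem, there is a polynomial $p(x)$ of degree $O(m)$ such that $\lambda=p/\theta(z)$ satisfies $|\lambda-1|\le\frac1{10N}$ on $I$. Then $pr_0=\lambda\,\Theta(z)$ and $pr_1=\lambda q\,\Theta(z+a)$. Lemma~\ref{lem:doubling} gives
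\[U:=U_m(pr_0)=\lambda^N\theta(Nz;N\tau),\qquad V:=V_m^a(pr_1,pr_0)=\lambda^Nq\,\theta(Nz+a;N\tau).\]
By \eqref{eq:near1}, we have $|U-1|\le\frac12$ and $V/U=q+O(2^{-N})$.

\emph{Computing $\zeta$.} In the same way,
\[V_m^{ta}(pr_t,pr_0)=\lambda^N\,\frac{\theta(z)}{\theta(z+ta)}\,\theta(Nz+ta;N\tau).\]
Differentiate at $t=0$. The constants $\theta(ta+\nu/2;2^j\tau)$ are even functions of $t$, so their derivatives vanish. Since $V_m^0$ is linear in its first argument,
\[W:=V_m^0(p\dot r,pr_0)=\lambda^N\bigl((\partial_a\theta)(Nz;N\tau)-\zeta\,\theta(Nz;N\tau)\bigr).\]
Cauchy's estimate on $|t|\le1$ and \eqref{eq:near1} give $|(\partial_a\theta)(Nz;N\tau)|\le2^{-N}$. Thus $W/U=-\zeta+O(2^{-N})$.

\emph{The size.} Take $N=O(n)$ large enough, and divide by $U$ using \eqref{eq:recip} with $2^J=N$. This yields a division-free circuit of size $O(\log n)$ which computes $q$ and $\zeta$ within $2^{-n-1}$ from the inputs $p,r_0,r_1,\dot r$. These inputs and the constants of this circuit are bounded independently of $n$. By Lemma~\ref{lem:sens}, it suffices to supply the inputs to $n^{O(1)}$ bits. This costs $O(\log n)$ further gates, because $p$ has degree $O(\log n)$ and the other inputs are fixed functions in $\Lc$.
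\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abel}]
The differential $\omega=f'\,dx$ on $X$ has no poles on $I$, and its residues sum to zero. Hence $\omega=\omega_0+\sum_{i\ge1} c_i\omega_i$, where $\omega_0$ has no residues and each of the finitely many other $\omega_i$ has two simple poles with residues $\pm1$. All poles of these differentials can be taken among those of $\omega$.

For $i\ge1$, the function $\exp\int\omega_i$ is meromorphic on $\widetilde X$, and deck transformations multiply it by constants. Adding a suitable linear combination of the coordinates $z_l$ of $z$ to $\int\omega_i$ makes the multipliers along the $A$-cycles equal to $1$. The exponential then becomes multiplicative. Similarly, $\int\omega_0$ is meromorphic on $\widetilde X$ and becomes additive after subtracting a linear combination of the $z_l$. Finally, each $e^{2\pi iz_l}$ is multiplicative.

So $f$ is a linear combination of an additive function without poles on $I$ and of logarithms of multiplicative functions without zeros or poles on $I$. Lemma~\ref{lem:periods} and Corollary~\ref{cor:closure} give $f\in\Lc$.
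\end{proof}

The lower bound uses only that the functions in question are multivalued.

\begin{lemma}[Lower bound]\label{lem:lower}
Let $f$ be analytic on $I$. Suppose that analytic continuation along some closed path based in $I$ changes $f$ into a different germ $f_1$. Then $C_f(n)\ge\log_2n-O(1)$.
\end{lemma}

\begin{proof}
A circuit of size $s$ computes a rational function $P/Q$ with $\deg P,\deg Q\le d=2^s$. Suppose it is within $\eps=2^{-n}$ of $f$ on $I$. Fix a subinterval $J\subseteq I$ of positive length on which $f_1$ is defined and $f-f_1$ has no zero. Normalize $Q$ so that $\max_J|Q|=1$.

Below, $c>1$ denotes varying constants that depend only on $f$, $J$ and the path. A polynomial of degree at most $d$ is bounded on any fixed bounded set by $c^d$ times its maximum on $J$. Since $|P|\le(|f|+1)|Q|$ on $J$, both $P$ and $Q$ are bounded by $c^d$ on such a set.

Attach a thin strip around the path to a neighborhood of $I$. This gives a simply connected Riemann domain on which $f$ continues to a bounded holomorphic function, with a second copy of $J$ at the far end. On this domain $F=P-Qf$ satisfies $|F|\le c^d$, and on $I$ it satisfies $|F|\le\eps c^d$. The two-constants theorem \cite[Section~4.3]{Ransford} gives $|F|\le\eps^\beta c^d$ on the second copy of $J$. Here $\beta\in(0,1]$ is a lower bound for the harmonic measure of $I$ seen from that copy.

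Subtracting the values on the two copies yields $|Q\,(f-f_1)|\le2\eps^\beta c^d$ on $J$. Hence $1\le\eps^\beta c^d$, and so $n=O(2^s)$.
\end{proof}

\begin{theorem}[Optimal rational complexity]\label{thm:main}
Let $f$ be analytic on $I$ and not a rational function. Suppose that $f'$ is algebraic over $\C(x)$, or that $I\subset(0,\infty)$ and $f=x^\alpha$ with $\alpha$ real. Then
\[\log_2n-O(1)\le C_f(n)\le C_f^\times(n)=O(\log n).\]
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:abel} or Corollary~\ref{cor:closure}. By Lemma~\ref{lem:lower}, it remains to see that $f$ is multivalued. This is clear for $x^\alpha$ with $\alpha\notin\Z$.

If $f'$ is algebraic, then $f$ continues along all paths avoiding a finite set. Were this continuation single-valued, $f'$ would be a single-valued algebraic function, hence rational, and its residues would vanish. Then $f$ would be rational.
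\end{proof}

\begin{example}[Matrix logarithms]
A division-free circuit computes a polynomial and can be evaluated at a matrix. Fix $I\subset(0,\infty)$. By the spectral theorem, $O(\log\log(1/\eps))$ matrix products and linear combinations approximate $\log A$ within $\eps$ in operator norm, for every Hermitian $A$ with spectrum in $I$. No inverses or square roots are needed.
\end{example}

Finally, inverting the logarithm gives a bound for the exponential function.

\begin{theorem}[Closure under exponentials]\label{thm:exp}
If $h\in\Ec$, then $e^h\in\Ec$. Consequently, $\Ec$ contains every function obtained from $x$ and constants by sums, products, exponentials, logarithms of functions without zeros on $I$, and simple roots as in Lemma~\ref{lem:alg}(1).
\end{theorem}

\begin{proof}
Since $e^h=(e^{h/M})^M$, it suffices to approximate $e^x$ on the disc $|x|\le\frac18$. Let $d=\max(2,\lceil\log_2n\rceil)$, and let $E_d$ be the Taylor polynomial of $\exp$ of degree $d$. The circuit maintains a value $y=e^{x-\delta}$ with $|\delta|\le2^{-b}$, starting from $y=1$ and $b=3$. Such a value lies in $D$, and $\delta=x-\log y$.

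In one round, Corollary~\ref{cor:log} provides $\tilde\delta$ with $|\tilde\delta-\delta|\le2^{-db-1}$, and $y$ is replaced by $yE_d(\tilde\delta)$. We have $|\tilde\delta|\le\frac{17}{16}2^{-b}$, so $E_d(\tilde\delta)=e^{\tilde\delta}(1+\sigma)$ with
\[|\sigma|\le e^{2|\tilde\delta|}\,\frac{|\tilde\delta|^{d+1}}{(d+1)!}\le2^{-db-4}.\]
The new residual is $\delta-\tilde\delta-\log(1+\sigma)$, whose modulus is at most $2^{-db}$. Each round therefore multiplies $b$ by $d$.

After $O(\log n/\log\log n)$ rounds we have $b\ge n+1$, and then $|y-e^x|\le2^{-n}$. A round costs $O(d+\log(dn))=O(\log n)$ gates, which proves the first claim. The second follows with Lemma~\ref{lem:alg} and Corollary~\ref{cor:closure}.
\end{proof}

\section{Conclusion}

This article shows that the logarithm has rational complexity $\Theta(\log n)$, as does every non-integer real power and every non-rational Abelian integral. Rational complexity therefore does not separate these transcendental functions from the algebraic ones. One bilinear iteration on theta values gives all of these upper bounds.

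Two questions are left open. The exponential function is only shown to have complexity $O(\log^2n/\log\log n)$, and we do not know whether $O(\log n)$ is possible. We also do not know whether the bound for the logarithm survives when the constants must themselves be built from $0$ and $1$.

\appendix
\section{Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:sens}]
Treat the at most $2s$ inputs and constants as variables. If they all have modulus at most $B$, induction shows that the $j$-th gate has modulus at most $B^{2^j}$. By Cauchy's estimate, each partial derivative of the output is at most $2B^{2^s}$ on the polydisc of radius $B-\frac12$. Integrating along the segment between the two argument vectors gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:alg}]
(1) Approximate the coefficients of $P$ within $\eta$, obtaining $\widetilde P$. For small $\eta$, compactness and the implicit function theorem give at each $x\in I$ a root $\tilde y$ of $\widetilde P$ with $|\tilde y-y|=O(\eta)$. Moreover, $|\widetilde P'(\tilde y)|$ is bounded below uniformly in $x$ and $\eta$.

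Consider Ulm's division-free form of Newton's method \cite{Ulm}, which maps $(Y,Z)$ to
\[Y^+=Y-Z\widetilde P(Y),\qquad Z^+=Z\bigl(2-Z\widetilde P'(Y^+)\bigr).\]
It fixes $\bigl(\tilde y,1/\widetilde P'(\tilde y)\bigr)$, and its differential vanishes there. Its second derivatives nearby are uniformly bounded. So there is a constant $c\ge1$, independent of $x$ and $\eta$, such that one step takes a point at distance $r\le1/(2c)$ from the fixed point to distance at most $cr^2$.

Start from two fixed polynomials in $x$ that together approximate $(y,1/P'(y))$ within $1/(4c)$. Take $\eta$ to be a small constant multiple of $2^{-n}$. After $\log_2n+O(1)$ steps of constant size, $Y$ is within $2^{-n}$ of $y$.

(2) Let $P\in\C[x,Y]$ be irreducible with $P(x,y)=0$. The analytic function $\Delta=P_Y(x,y)$ is not identically zero. Let $b$ be the monic polynomial whose zeros are those of $\Delta$ on $I$, with the same multiplicities. By Hermite interpolation, there is a polynomial $p$ such that $v=(y-p)/b^2$ is analytic on $I$. Then
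\[P(x,p+b^2Y)=P\bigl(x,y+b^2(Y-v)\bigr)=\Delta\,b^2(Y-v)+b^4R(Y),\]
where $R$ is a polynomial with coefficients analytic on $I$. The coefficients on the left are polynomials in $x$, and the right side shows that they are divisible by $b^3$. Hence $b^{-3}P(x,p+b^2Y)\in\C[x,Y]$. This polynomial has the root $v$, and its $Y$-derivative there is $\Delta/b$, which has no zero on $I$. Part (1) gives $v\in\Lc$, and so $y=p+b^2v\in\Lc$.
\end{proof}

\end{document}
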